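# Gap rigidity in locally symmetric spaces and property (T)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eyssidieux and Mok asked when a compact complex submanifold of a quotient of a bounded symmetric domain $\Omega$, with small second fundamental form and modelled on a totally geodesic $D\subset\Omega$, must be totally geodesic. We prove that this holds for every pair $(\Omega,D)$ in which $D$ has no rank-one factor, and for all other pairs outside an explicit exceptional class. We also give counterexamples with $D=\mathbb B^2$ and $D=\mathbb B^3$. For minimal submanifolds modelled on a symmetric space $Y$ of noncompact type, we show that gap rigidity holds in every ambient symmetric space of noncompact type if and only if $\operatorname{Isom}(Y)$ has Kazhdan's property (T).

## 1. Introduction

### The problem and previous results

Let $\Omega$ be a bounded symmetric domain with its Bergman metric, and let $\Gamma\subset\operatorname{Aut}(\Omega)$ be discrete and torsion-free. A connected compact complex submanifold $S\subset\Gamma\backslash\Omega$ is *$\epsilon$-geodesic* if its second fundamental form satisfies $|\sigma|\le\epsilon$.

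Eyssidieux and Mok [EM95] showed that for small $\epsilon$ such an $S$ is modelled on exactly one totally geodesic complex submanifold $D\subset\Omega$, up to automorphisms (see §5). *Gap rigidity holds for $(\Omega,D)$* if there is an $\epsilon>0$, independent of $\Gamma$ and $S$, such that every $\epsilon$-geodesic $S$ modelled on $D$ is totally geodesic. Their problem is to decide when it holds.

To my knowledge, the previous positive results are the following.

* Diagonal embeddings $D\subset D^k$ [EM95].
* The hyperrigid embeddings of Eyssidieux [E].
* Diagonal disks of maximal polydisks in tube domains, and the pairs $(D^{IV}_n,D^{IV}_k)$, by Mok [M].
* All $(H_3)$-embeddings into irreducible domains [EM04, Theorem 3]. This is the most general result. These embeddings form a subclass of Satake's $(H_2)$-embeddings.
* The pairs $(D\times D,D\times\{0\})$ with $D$ irreducible of rank at least two [EM04, Proposition 4].

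For $(H_3)$-embeddings, [EM04] proves a stronger statement, gap rigidity in the Zariski topology, which we do not consider.

Gap rigidity fails for $(\Delta^2,\Delta\times\{0\})$ by [EM04, Theorem 1], and for $(\mathbb B^2,\mathbb B^1)$ by Bronstein [Br]. The case $(\mathbb B^k\times\mathbb B^k,\mathbb B^k\times\{0\})$, $k\ge2$, is stated as open at the end of [EM04, §1].

These results do not cover the standard inclusions of type I domains $D^I_{r,s}\subsetneq D^I_{p,q}$ with $r,s\ge2$, or of Siegel spaces $D^{III}_h\subsetneq D^{III}_g$ with $h\ge2$.

### New results

Let $X$ be a symmetric space of noncompact type and $G$ an open subgroup of its isometry group. For complex submanifolds of $X=\Omega$ we take $G=\operatorname{Aut}(\Omega)$. Let $Y\subset X$ be a complete totally geodesic submanifold without Euclidean factor, and let $o\in Y$.

A tangent plane of $X$ is *$\varepsilon$-close to $Y$* if some element of $G$ carries it to the graph of a linear map $T_oY\to(T_oY)^\perp$ of norm less than $\varepsilon$. This notion descends to every quotient $\Gamma\backslash X$. We write $H=\operatorname{tr}\sigma$ for the mean curvature.

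**Theorem A.** *Suppose that no de Rham factor of $Y$ is a real or complex hyperbolic space. There are $\varepsilon,C>0$, depending only on $(X,Y)$, with the following property.*

*Let $\Gamma\subset G$ be discrete and torsion-free. Let $f:M\to\Gamma\backslash X$ be an immersion of a connected manifold whose induced metric is complete and of finite volume. If all tangent planes of $f$ are $\varepsilon$-close to $Y$, then*
$$\int_M|\sigma|^2\le C\int_M|H|^2 .$$
*If moreover $f$ is minimal, then it is totally geodesic, and $f(M)$ is the image of a translate of $Y$.*

No bound on $\sigma$ is assumed.

For complex submanifolds we can also allow rank-one factors. Let $R$ be the curvature tensor of $\Omega$. If $B\cong\mathbb B^k$, $k\ge1$, is a factor of $D$, then $R(u,\bar u)u=\kappa_Bu$ for all unit vectors $u\in T^{1,0}_oB$, with a constant $\kappa_B\neq0$.

**Definition.** A nonzero $(1,0)$-vector $x$ normal to $D$ at $o$ is *exceptional* if there are a ball factor $B$ of $D$ and a number $\lambda\in\{0,\frac12\}$ such that

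* $R(u,\bar u)x=\lambda\kappa_Bx$ for all unit vectors $u\in T_o^{1,0}B$, and
* $R(w,\bar w)x=0$ for all $(1,0)$-vectors $w$ tangent to another factor of $D$.

The prototypes are the normal vectors of $\mathbb B^k\times\{0\}\subset\mathbb B^k\times\Delta$, with $\lambda=0$, and of $\mathbb B^k\subset\mathbb B^{k+1}$, with $\lambda=\frac12$.

**Theorem B.** *Suppose that $(\Omega,D)$ has no exceptional vector. There is an $\varepsilon>0$ such that every complete immersed complex submanifold of finite volume in any $\Gamma\backslash\Omega$, with all tangent planes $\varepsilon$-close to $D$, is totally geodesic.*

**Corollary C.** *Gap rigidity holds for every pair $(\Omega,D)$ without exceptional vectors. In particular it holds:*

1. *whenever all irreducible factors of $D$ have rank at least two, for every $\Omega$ and every embedding;*
2. *for every $(H_2)$-embedding;*
3. *for $\mathbb B^k$ embedded as the first row of $D^I_{p,k}$, where $p,k\ge2$.*

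The hypotheses cannot be dropped.

**Theorem D.** *(a) Suppose that $Y$ has a real or complex hyperbolic factor, and let $X=Y\times\mathbb RH^2$. Then quotients of $X$ contain closed minimal submanifolds that are not totally geodesic, with $\sup|\sigma|$ arbitrarily small and tangent planes arbitrarily close to $Y$.*

*(b) Suppose that $D$ has a factor $\mathbb B^k$ with $k\le3$, and that $D=D\times\{0\}$ lies in a totally geodesic complex submanifold $D\times\Delta\subset\Omega$. Then gap rigidity fails for $(\Omega,D)$. In particular it fails for $(\mathbb B^k\times\mathbb B^k,\mathbb B^k\times\{0\})$ when $k=2,3$.*

By the theorems of Kazhdan and Kostant, the hypothesis of Theorem A says that $\operatorname{Isom}(Y)$ has property (T). Theorems A and D(a) therefore give the characterization in the abstract.

We do not decide all the exceptional pairs. For example, our results say nothing about $(\mathbb B^n,\mathbb B^k)$ with $2\le k<n$, or about $(\mathbb B^k\times\Delta,\mathbb B^k\times\{0\})$ with $k\ge4$.

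### Method

We borrow the recentring by automorphisms from the scheme by which Ding and Yuan [DY], building on ideas of Mok and Yang, proved the uniqueness of holomorphic isometries of balls of maximal dimension. They use automorphisms to bring a tangent plane close to a model plane, and put it in normal form modulo the isotropy group. The leading term of an exact identity then forces the remaining deformation to vanish.

Their identity comes from the Bergman kernel. Ours comes from the Maurer–Cartan equation, and its leading term is definite modulo a divergence. The algebra behind this definiteness is that of the vanishing theorems of Matsushima [Ma], Matsushima–Murakami [MM] and Raghunathan [R]; see also [MSY]. Those theorems cannot be applied to $M$, which is not known to be locally symmetric. We prove the pointwise statements that we need.

## 2. Algebra

Let $K\subset G$ be the stabilizer of $o$, and let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. Using multiples of the Killing forms of the simple ideals, extend the metric of $\mathfrak p=T_oX$ to a $K$-invariant inner product on $\mathfrak g$. Then $\mathfrak k\perp\mathfrak p$, the operators $\operatorname{ad}\mathfrak p$ are symmetric, and the operators $\operatorname{ad}\mathfrak k$ are skew. We extend it to a Hermitian product on $\mathfrak g_{\mathbb C}$. We often write $u\cdot x$ for $[u,x]$.

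Put
$$\mathfrak m=T_oY,\qquad \mathfrak k_Y=[\mathfrak m,\mathfrak m],\qquad \mathfrak h=\mathfrak k_Y\oplus\mathfrak m .$$
The algebra $\mathfrak k_Y$ acts faithfully on $\mathfrak m$. Let $L\subset K$ be the stabilizer of $\mathfrak m$, with Lie algebra $\mathfrak l$. Define orthogonal $L$-invariant decompositions
$$\mathfrak k=\mathfrak l\oplus\mathfrak q,\qquad \mathfrak p=\mathfrak m\oplus\mathfrak n,\qquad \mathfrak n=\mathfrak n_0\oplus\mathfrak n_1,$$
where $\mathfrak n_0=\{x\in\mathfrak n:[\mathfrak m,x]=0\}$. The symmetric operators $\operatorname{ad}\mathfrak m$ preserve $\mathfrak l\oplus\mathfrak m$ and kill $\mathfrak n_0$. Hence
$$[\mathfrak m,\mathfrak q]\subset\mathfrak n_1,\qquad[\mathfrak m,\mathfrak n]\subset\mathfrak q. \tag{1}$$

Fix an orthonormal basis $(e_i)$ of $\mathfrak m$. For $\alpha\in\operatorname{Hom}(\mathfrak m,\mathfrak g)$, write $\alpha_i=\alpha(e_i)$ and set
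$$(\delta\alpha)_{ij}=e_i\cdot\alpha_j-e_j\cdot\alpha_i,\qquad \delta^*\alpha=\sum_ie_i\cdot\alpha_i .$$
For skew tensors, norms and inner products are sums over $i<j$.

The operator $\mathcal C=\sum_i(\operatorname{ad}e_i)^2$ on $\mathfrak g$ is nonnegative and commutes with $\mathfrak k_Y$. Its kernel is the centralizer of $\mathfrak m$. It is positive definite on $\mathfrak m$, because $Y$ has no Euclidean factor.

We say that $Y$ *satisfies (T)* if it has no real or complex hyperbolic factor. Fix a maximal abelian subalgebra $\mathfrak t\subset\mathfrak k_Y$. Weights are always counted with multiplicity.

**Lemma 1.** *If $Y$ satisfies (T) and $0\ne t\in i\mathfrak t$, then at least two weights $\beta$ of $\mathfrak m_{\mathbb C}$ have $\beta(t)>0$.*

*Proof.* We may assume that $Y$ is irreducible. For the quaternionic hyperbolic space $\mathbb HH^n$, $n\ge2$, the weights are $\pm a_j\pm b$ with $1\le j\le n$. For the Cayley plane they are $\frac12(\pm a_1\pm a_2\pm a_3\pm a_4)$. In both cases the claim is immediate.

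Suppose that $Y$ has rank at least two and the claim fails. Then some $\xi\in\mathfrak k_Y$ acts on $\mathfrak m$ with rank two. After scaling, there are orthonormal $u,v\in\mathfrak m$ such that $\xi\cdot u=v$, $\xi\cdot v=-u$, and $\xi$ kills $\{u,v\}^\perp$.

Choose a maximal abelian subspace $\mathfrak a\subset\mathfrak m$ containing $u$, and put $\mathfrak a'=\mathfrak a\cap u^\perp\neq0$. For $w\in\mathfrak a$ we have $\langle v,w\rangle=-\langle\xi,[u,w]\rangle=0$. Thus $\xi$ commutes with $\mathfrak a'$, and so does $v=[\xi,u]$.

For a restricted root $\gamma$, let $\mathfrak m_\gamma\subset\mathfrak m$ be the subspace on which $(\operatorname{ad}w)^2=\gamma(w)^2$ for all $w\in\mathfrak a$. Suppose that $\gamma|_{\mathfrak a'}\ne0$. Then $\mathfrak m_\gamma$ is orthogonal to $u$ and $v$, so the automorphism $\exp(\pi\operatorname{ad}\xi)$ fixes it pointwise. This automorphism acts on $\mathfrak a$ as the reflection $s$ in $\mathfrak a'$. Hence $\gamma\circ s=\pm\gamma$. The sign is $+$ because $\gamma|_{\mathfrak a'}\neq0$, and so $\gamma(u)=0$.

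Every root therefore vanishes on $\mathfrak a'$ or on $u$. This contradicts the irreducibility of the restricted root system. ∎

We will use the following standard fact. Fix any invariant inner product on $\mathfrak k_Y$, with orthonormal basis $(X_a)$, and put $\Theta=-\sum_aX_a\otimes X_a$. On the tensor product of irreducible unitary modules with highest weights $\beta$ and $\mu$,
$$\Theta\le\langle\beta,\mu\rangle. \tag{2}$$
Indeed, on a component of highest weight $\nu$, the operator $\Theta$ is the scalar $\frac12(c_\nu-c_\beta-c_\mu)$, where $c_\nu$ denotes the Casimir eigenvalue. Moreover $c_\nu\le c_{\beta+\mu}=c_\beta+c_\mu+2\langle\beta,\mu\rangle$.

The next lemma is the positivity that underlies [R].

**Lemma 2.** *Suppose that $Y$ satisfies (T). If $\alpha\in\operatorname{Hom}(\mathfrak m,\mathfrak g)$ satisfies $\delta\alpha=0$ and $\delta^*\alpha=0$, then $[\mathfrak m,\alpha(\mathfrak m)]=0$.*

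*Proof.* We may discard the component of $\alpha$ in $\ker\mathcal C$, and must then show that $\alpha=0$. Give $\mathfrak k_Y$ the inner product induced from $\mathfrak g$, so that $[e_i,e_j]=-\sum_a\langle X_a\cdot e_i,e_j\rangle X_a$. Regard $\alpha$ as $\sum e_i\otimes\alpha_i$. Expanding the squares gives
$$|\delta\alpha|^2+|\delta^*\alpha|^2=\sum_j\langle\mathcal C\alpha_j,\alpha_j\rangle-\sum_{i,j}\langle[e_i,e_j]\cdot\alpha_i,\alpha_j\rangle=\langle(1\otimes\mathcal C-\Theta)\alpha,\alpha\rangle .$$
Decompose $(\ker\mathcal C)^\perp_{\mathbb C}$ orthogonally into irreducible $\mathfrak k_Y$-modules $U$, on each of which $\mathcal C$ is a scalar $c>0$. It suffices to show that $\Theta<c$ on $\mathfrak m_{\mathbb C}\otimes U$.

Let $\mu$ be the highest weight of $U$. If $\mu=0$, then $\Theta=0$. Otherwise, let $v\in U$ be a unit vector of weight $\mu$, and let $(u_\beta)$ be a unitary basis of weight vectors of $\mathfrak m_{\mathbb C}$. The bracket $[u_\beta,\bar u_\beta]$ is the element of $i\mathfrak t$ dual to $\beta$, so
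$$|\bar u_\beta\cdot v|^2-|u_\beta\cdot v|^2=\langle\beta,\mu\rangle .$$
Consequently
$$c=\sum_\beta|\bar u_\beta\cdot v|^2\ \ge\sum_{\langle\beta,\mu\rangle>0}\langle\beta,\mu\rangle\ >\ \max_\beta\langle\beta,\mu\rangle ,$$
where the strict inequality is Lemma 1. Now apply (2). ∎

Let $\zeta=(\zeta_{ij})$ be a two-tensor on $\mathfrak m$ with values in a Euclidean space, and put $(\operatorname{alt}\zeta)_{ij}=\zeta_{ij}-\zeta_{ji}$. For a symmetric operator $Q$ on $\Lambda^2\mathfrak m$, set
$$Q_{ijkl}=\langle Q(e_i\wedge e_j),e_k\wedge e_l\rangle,\qquad q_Q(\zeta)=\sum_{i,j,k,l}Q_{ijkl}\langle\zeta_{ik},\zeta_{jl}\rangle .$$
For the identity operator this gives
$$q_I(\zeta)=|\operatorname{tr}\zeta|^2+|\operatorname{alt}\zeta|^2-|\zeta|^2. \tag{3}$$
Let $\Pi$ be the orthogonal projection of $\Lambda^2\mathfrak m$ onto the kernel of the bracket $\Lambda^2\mathfrak m\to\mathfrak k_Y$.

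**Lemma 3.** *If $Y$ satisfies (T), there is a $c>0$ such that*
$$q_\Pi(\zeta)\le|\operatorname{tr}\zeta|^2+|\operatorname{alt}\zeta|^2-c|\zeta|^2\quad\text{for all }\zeta.$$

*Proof.* We may assume that $\zeta$ is real-valued. The operator $I-\Pi$ is the projection onto $\mathfrak k_Y\subset\mathfrak{so}(\mathfrak m)=\Lambda^2\mathfrak m$. This time give $\mathfrak k_Y$ the inner product induced from $\Lambda^2\mathfrak m$. Then $(I-\Pi)_{ijkl}=\sum_a(X_a)_{ij}(X_a)_{kl}$, and so
$$q_\Pi(\zeta)=q_I(\zeta)+\langle\Theta\zeta,\zeta\rangle .$$
For this inner product, $|t|^2=\sum_{\beta(t)>0}\beta(t)^2$ on $i\mathfrak t$. By Lemma 1, $\beta(t)^2<|t|^2$ for every weight $\beta$ and every $t\ne0$. Hence all weights have length less than $1$. By (2), $\Theta\le\max_\beta|\beta|^2<1$ on $\mathfrak m\otimes\mathfrak m$. The claim follows from (3). ∎

Now let $(X,Y)=(\Omega,D)$. A superscript $\pm$ denotes the $\pm i$-eigenspace of the complex structure. Recall that $\mathfrak p^+$ and $\mathfrak p^-$ are abelian.

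**Lemma 4.** *Suppose that $D$ has a ball factor and that $(\Omega,D)$ has no exceptional vector. Then:*

1. $\mathfrak n_0=0$;
2. *if $\varphi:\mathfrak m\to\mathfrak n$ is complex-linear, $\delta\varphi=0$ and $\delta^*\varphi=0$, then $\varphi=0$;*
3. *if $\tau:\mathfrak m\to\mathfrak q$ is real-linear, $\delta\tau=0$ and $\delta^*\tau=0$, then $\tau=0$.*

*Proof.* The $(1,0)$-part of a nonzero vector of $\mathfrak n_0$ would be exceptional with $\lambda=0$. This proves the first assertion.

Next we show that $\delta\alpha=0$ and $\delta^*\alpha=0$ imply
$$\mathfrak m^-\cdot\alpha(\mathfrak m^+)=0. \tag{4}$$
Let $(u_i)$ be a unitary basis of $\mathfrak m^+$, and put $a_i=\alpha(u_i)$ and $b_i=\alpha(\bar u_i)$. From $\delta\alpha=0$ we get $\bar u_j\cdot a_i=u_i\cdot b_j$. Hence $0=\delta^*\alpha=2\sum_i\bar u_i\cdot a_i$. Since $\mathfrak m^-$ is abelian,
$$\sum_{i,j}|\bar u_j\cdot a_i|^2=\sum_{i,j}\langle\bar u_j\cdot a_i,u_i\cdot b_j\rangle=\sum_j\Big\langle\bar u_j\cdot\sum_i\bar u_i\cdot a_i,\ b_j\Big\rangle=0 .$$
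This proves (4).

The space $\varphi(\mathfrak m^+)\subset\mathfrak n^+$ commutes with $\mathfrak m^+$, and by (4) also with $\mathfrak m^-$. Since $\mathfrak n_0=0$, we get $\varphi=0$.

For the third assertion, put $s(u,v)=u\cdot\tau(v)\in\mathfrak n^+$ for $u,v\in\mathfrak m^+$. This is symmetric because $\delta\tau=0$. It suffices to show that $s=0$. Indeed, by (4) the values of $\tau$ then centralize $\mathfrak m$, and so lie in $\mathfrak l\cap\mathfrak q=0$. There are three cases.

*The vectors $u,v$ are tangent to different factors.* Then $[\bar v,u]=0$, and (4) gives
$$|s(u,v)|^2=\langle u\cdot\tau(v),v\cdot\tau(u)\rangle=\langle u\cdot(\bar v\cdot\tau(v)),\tau(u)\rangle=0 .$$

*They are tangent to one factor of rank at least two.* By (4), the restriction of $\tau$ to this factor satisfies the hypotheses of Lemma 2 for that factor. So $s(u,v)=0$.

*They are tangent to one ball factor $B$.* In this case all of $u,u',v,w$ denote vectors in $T^{1,0}_oB$. There is a constant $\kappa$ such that $h=[u,\bar u]$ satisfies $h\cdot u=\kappa|u|^2u$. Put $y=\tau(v)$. Then $\bar u\cdot y=0$ and $u\cdot(u\cdot y)=0$, so
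$$0=\bar u\cdot(u\cdot(u\cdot y))=-h\cdot(u\cdot y)-u\cdot(h\cdot y)=-2h\cdot(u\cdot y)+\kappa|u|^2\,u\cdot y .$$
Thus $[u,\bar u]\cdot s(u,v)=\frac\kappa2|u|^2s(u,v)$. Polarizing in $\bar u$ shows that, for each fixed $w$, the trilinear map
$$(u,u',v)\longmapsto[u,\bar w]\cdot s(u',v)-\tfrac\kappa2\langle u,w\rangle\, s(u',v)$$
vanishes when $u=u'$. It is therefore skew in $(u,u')$ and symmetric in $(u',v)$, and hence zero.

So $x=s(u',v)$ satisfies $[u,\bar u]\cdot x=\frac\kappa2|u|^2x$ for all $u$. Also $x$ commutes with the tangent spaces of the other factors, by (4) and because $\mathfrak p^+$ is abelian. Since $R(u,\bar u)=-\operatorname{ad}[u,\bar u]$, a nonzero $x$ would be exceptional with $\lambda=\frac12$. Thus $s(u',v)=0$. ∎

## 3. Normal form and structure equations

Let $\operatorname{Gr}$ be the Grassmannian of subspaces of $\mathfrak p$ of dimension $\dim Y$. Taking graphs identifies $\operatorname{Hom}(\mathfrak m,\mathfrak n)$ with a neighbourhood of $\mathfrak m$ in $\operatorname{Gr}$.

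The tangent space of the compact orbit $K\cdot\mathfrak m$ consists of the maps $\operatorname{ad}\xi|_{\mathfrak m}$ with $\xi\in\mathfrak q$. We have $\langle\Phi,\operatorname{ad}\xi|_{\mathfrak m}\rangle=-\langle\delta^*\Phi,\xi\rangle$. By (1), the normal space of the orbit is therefore
$$\mathcal N=\{\Phi\in\operatorname{Hom}(\mathfrak m,\mathfrak n):\delta^*\Phi=0\}.$$
Let $\mathcal N_\varepsilon$ be its open ball of radius $\varepsilon\le1$. By the tubular neighbourhood theorem, for small $\varepsilon$ the map
$$K\times_L\mathcal N_\varepsilon\to\operatorname{Gr},\qquad[k,\Phi]\mapsto k\cdot\operatorname{graph}\Phi ,$$
is a diffeomorphism onto an open neighbourhood of the orbit. It thus suffices to prove Theorems A and B assuming that every tangent plane of $f$ is a $G$-translate of the graph of an element of $\mathcal N_\varepsilon$, for a suitably small $\varepsilon$.

From now on, the constants $c,C$ and those implicit in $O(\cdot)$ depend only on $(X,Y)$. In particular they do not depend on $\varepsilon$, $\Gamma$ or $f$.

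Define
$$P=\{(y,\Gamma g)\in M\times\Gamma\backslash G:\ f(y)=\Gamma g\,o,\ \ g^{-1}df(T_yM)=\operatorname{graph}\Phi\text{ for some }\Phi\in\mathcal N_\varepsilon\}.$$
This is a principal $L$-bundle over $M$. Pull back the Maurer–Cartan form to $P$, and decompose it as
$$\omega=g^{-1}dg=A+\tau+\theta+\varphi\ \in\ \mathfrak l\oplus\mathfrak q\oplus\mathfrak m\oplus\mathfrak n .$$
Here $A$ is a connection on $P$, and the other three forms are horizontal and equivariant. The form $\theta+\varphi$ represents $df$, so $\varphi=\Phi\circ\theta$.

The form $\theta$ identifies $TM$ with $P\times_L\mathfrak m$. We give $M$ the metric $|\theta|^2$, which is uniformly equivalent to the induced metric $|\theta|^2+|\varphi|^2$. The connection $A$ induces metric connections $\nabla$ on all the associated bundles. Every $L$-equivariant algebraic operation, such as $\delta$, $\delta^*$ or $\Pi$, is parallel.

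We compute in a local section of $P$, and identify $e_i$ with the vector field on which $\theta$ takes the value $e_i$. Write $\nabla_i\varphi_j=(\nabla_{e_i}\varphi)(e_j)$, and put
$$\rho^2=|\varphi|^2+|\tau|^2+|\nabla\varphi|^2 .$$
By construction,
$$|\varphi|<\varepsilon,\qquad\delta^*\varphi=0. \tag{5}$$

Let $T$ be the torsion of $\nabla$ on $TM$, and let $F$ be the curvature of $A$. The Maurer–Cartan equation is $d\omega(e_i,e_j)+[\omega_i,\omega_j]=0$. By (1), its four components are
$$\begin{aligned}
T_{ij}&=-([\tau_i,\varphi_j]-[\tau_j,\varphi_i])_{\mathfrak m},\\
F_{ij}+[e_i,e_j]&=-([\tau_i,\tau_j]+[\varphi_i,\varphi_j])_{\mathfrak l},\\
\nabla_i\varphi_j-\nabla_j\varphi_i+\varphi(T_{ij})+(\delta\tau)_{ij}&=-([\tau_i,\varphi_j]-[\tau_j,\varphi_i])_{\mathfrak n},\\
\nabla_i\tau_j-\nabla_j\tau_i+\tau(T_{ij})+(\delta\varphi)_{ij}&=-([\tau_i,\tau_j]+[\varphi_i,\varphi_j])_{\mathfrak q}.
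\end{aligned}$$
Therefore
$$T=O(\varepsilon\rho),\qquad F_{ij}=-[e_i,e_j]+O(\rho^2), \tag{6}$$
$$\operatorname{alt}\nabla\varphi=-\delta\tau+O(\varepsilon\rho),\qquad \operatorname{alt}\nabla\tau=-\delta\varphi+O(\rho^2). \tag{7}$$

The Levi-Civita connection of $X$ pulls back to $\nabla+\operatorname{ad}\tau$ on $P\times_L\mathfrak p$. Since $df(e_j)=e_j+\varphi_j$, the vector $\sigma_{ij}$ is the normal component of $\nabla_i\varphi_j+[\tau_i,e_j+\varphi_j]$. The normal projection differs from the projection onto $\mathfrak n$ by $O(\varepsilon)$. Hence
$$\sigma_{ij}=\nabla_i\varphi_j-e_j\cdot\tau_i+O(\varepsilon\rho).$$
In particular $\sigma$ and $H$ are $O(\rho)$. Taking the trace gives
$$\operatorname{tr}\nabla\varphi=\delta^*\tau+H+O(\varepsilon\rho). \tag{8}$$

## 4. Proof of Theorems A and B

Complex submanifolds of Kähler manifolds are minimal. So if $D$ has no ball factor, Theorem B is a special case of Theorem A. We may therefore assume one of the following.

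* **Case A:** $Y$ satisfies (T).
* **Case B:** the hypotheses of Lemma 4 hold, and $f$ is holomorphic. Then $\varphi$ is complex-linear, because its graph is a complex subspace.

For functions $a,b$ on $M$, write $a\equiv b$ if
$$a-b=\operatorname{div}W+O(\varepsilon\rho^2+|H|\rho)$$
for a smooth vector field $W=O(\rho)$ on $M$. For such a field, $\sum_i\nabla_iW_i=\operatorname{div}W+O(|T||W|)$. Hence $\sum_i\nabla_iW_i\equiv0$ by (6).

Call a function *controlled* if it is bounded above by a function $a\equiv0$. Sums and positive constant multiples of controlled functions are controlled, and so are $\varepsilon\rho^2$ and $|H|^2$. We will show that $\rho^2$ is controlled. Write $\varphi=\varphi^0+\varphi^1$ according to $\mathfrak n=\mathfrak n_0\oplus\mathfrak n_1$.

### Step 1: $|\tau|^2+|\varphi^1|^2$ is controlled

Consider the globally defined vector field
$$W_i=\sum_j\langle\tau_j,(\delta\varphi)_{ij}\rangle .$$
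It is $O(\rho)$, and
$$\sum_i\nabla_iW_i=\langle\operatorname{alt}\nabla\tau,\delta\varphi\rangle+\sum_{i,j}\langle e_i\cdot\tau_j,\nabla_i\varphi_j\rangle-\langle\delta^*\tau,\operatorname{tr}\nabla\varphi\rangle .$$

By (5) and (7), the first term is $-|\delta\varphi|^2+O(\varepsilon\rho^2)$.

For the second term, differentiate the normal form condition $\delta^*\varphi=0$. This gives $\sum_ie_i\cdot\nabla_j\varphi_i=0$, and so $\sum_{i,j}\langle e_i\cdot\tau_j,\nabla_j\varphi_i\rangle=0$. Subtracting this, and using (7), the second term becomes
$$\sum_{i,j}\langle e_i\cdot\tau_j,\nabla_i\varphi_j-\nabla_j\varphi_i\rangle=\langle\delta\tau,\operatorname{alt}\nabla\varphi\rangle=-|\delta\tau|^2+O(\varepsilon\rho^2).$$

By (8), the third term, including its sign, is $-|\delta^*\tau|^2+O(\varepsilon\rho^2+|H|\rho)$. We obtain the main identity
$$|\delta\varphi|^2+|\delta\tau|^2+|\delta^*\tau|^2\equiv0. \tag{9}$$

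Note that $\delta\varphi^1=\delta\varphi$ and $\delta^*\varphi^1=0$. The left side of (9) is thus a fixed nonnegative quadratic form on the finite-dimensional space of pairs $(\tau,\varphi^1)$ with $\delta^*\varphi^1=0$. In Case B we also require $\varphi^1$ to be complex-linear.

This form is positive definite. In Case A this follows from Lemma 2, since no nonzero vector of $\mathfrak q$ or $\mathfrak n_1$ centralizes $\mathfrak m$. In Case B it is Lemma 4. Hence $|\tau|^2+|\varphi^1|^2$ is controlled.

### Step 2: $|\nabla\varphi^1|^2$ is controlled

Let $\alpha$ be $\varphi^0$ or $\varphi^1$, and let $Q$ be $I$ or $\Pi$. Take the divergence of the vector field
$$W_i=\sum_{j,k,l}Q_{ijkl}\langle\alpha_k,\nabla_j\alpha_l\rangle .$$
Since $Q_{ijkl}$ is skew in $i,j$, the second derivatives enter only through the Ricci identity
$$(\nabla^2_{ij}-\nabla^2_{ji})\alpha=F_{ij}\,\alpha-\nabla_{T_{ij}}\alpha .$$
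Here $\xi\in\mathfrak l$ acts on $\alpha$ by $(\xi\alpha)(u)=[\xi,\alpha(u)]-\alpha([\xi,u])$. Using (6) and $|\alpha|<\varepsilon$, we get
$$q_Q(\nabla\alpha)\equiv r_Q(\alpha),\qquad\text{where}\quad r_Q(\alpha)=\tfrac12\sum_{i,j,k,l}Q_{ijkl}\big\langle\alpha_k,([e_i,e_j]\alpha)_l\big\rangle. \tag{10}$$

Take $Q=I$ and $\alpha=\varphi^1$. By (3),
$$|\nabla\varphi^1|^2\equiv|\operatorname{tr}\nabla\varphi^1|^2+|\operatorname{alt}\nabla\varphi^1|^2-r_I(\varphi^1).$$
By (7) and (8), the right side is at most $C(|\tau|^2+|\varphi^1|^2+|H|^2+\varepsilon\rho^2)$. This is controlled by Step 1.

### Step 3: $|\nabla\varphi^0|^2+|\varphi^0|^2$ is controlled

In Case B we have $\varphi^0=0$, so assume Case A. By (1), both $\delta\tau$ and $\delta^*\tau$ take values in $\mathfrak n_1$. The $\mathfrak n_0$-components of (7) and (8) therefore show that $|\operatorname{alt}\nabla\varphi^0|^2+|\operatorname{tr}\nabla\varphi^0|^2$ is controlled.

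By the definition of $\Pi$ we have $\sum_{i,j}\Pi_{ijkl}[e_i,e_j]=0$. Thus $r_\Pi=0$, and (10) gives $q_\Pi(\nabla\varphi^0)\equiv0$. Lemma 3 now shows that $|\nabla\varphi^0|^2$ is controlled.

Since $\mathfrak k_Y$ acts trivially on $\mathfrak n_0$,
$$-r_I(\varphi^0)=\sum_i\langle\varphi^0(e_i),\varphi^0(\mathcal Ce_i)\rangle\ge c|\varphi^0|^2 .$$
On the other hand, (10) and (3) give $-r_I(\varphi^0)\equiv-q_I(\nabla\varphi^0)\le|\nabla\varphi^0|^2$. So $|\varphi^0|^2$ is controlled too.

### Step 4: integration

Adding the three steps gives
$$\rho^2\le\operatorname{div}W+C(\varepsilon\rho^2+|H|\rho),\qquad |W|\le C\rho ,$$
with $C$ independent of $\varepsilon$. Fix $\varepsilon$ with $C\varepsilon\le\frac14$, and use $C|H|\rho\le\frac14\rho^2+C^2|H|^2$. After changing $W$ and $C$, we have the pointwise inequality
$$\rho^2\le\operatorname{div}W+C|H|^2,\qquad|W|\le C\rho .$$

Multiply by $\chi^2$, where $\chi$ is a compactly supported Lipschitz function with $0\le\chi\le1$, and integrate by parts. Since $2\chi|d\chi||W|\le\frac12\chi^2\rho^2+C|d\chi|^2$, we obtain
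$$\int_M\chi^2\rho^2\le C\int_M|H|^2+C\int_M|d\chi|^2 .$$
By completeness we can take $\chi=1$ on a ball of radius $r$, with $|d\chi|\le1/r$. As $M$ has finite volume, letting $r\to\infty$ gives
$$\int_M\rho^2\le C\int_M|H|^2 .$$

Since $\sigma=O(\rho)$, this proves the inequality of Theorem A. If $H=0$, then $\sigma=0$ and $\varphi=0$. Thus $f$ is totally geodesic, and its tangent planes are translates of $T_oY$. By completeness, $f(M)$ is the image of a translate of $Y$. This proves Theorems A and B. ∎

## 5. Proof of Corollary C

We first recall why an almost geodesic submanifold has a model [EM95].

**Lemma 5.** *For every $\varepsilon>0$ there is an $\epsilon>0$ with the following property. Each tangent plane of a compact $\epsilon$-geodesic complex submanifold of any $\Gamma\backslash\Omega$ is $\varepsilon$-close to some totally geodesic complex submanifold of $\Omega$.*

*Proof.* Otherwise there are submanifolds $S_j$ of a fixed dimension, with $\sup|\sigma_j|\to0$, and points of $S_j$ at which the conclusion fails. Lift to $\Omega$, and move these points to $o$ by automorphisms. After passing to a subsequence, the tangent planes at $o$ converge to a complex subspace $E$.

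The lifts are complete and have uniformly bounded second fundamental form. In Harish-Chandra coordinates they therefore contain uniformly bounded holomorphic graphs through $o$ over a fixed ball in $E$. A subsequence converges smoothly, and the limit has $\sigma=0$. So $E$ is tangent to a totally geodesic complex submanifold, a contradiction. ∎

Up to automorphisms, $\Omega$ has only finitely many totally geodesic complex submanifolds (Satake and Ihara; see [EM04]). Their tangent planes at $o$ form finitely many disjoint compact $K$-orbits. By Lemma 5 and connectedness, for small $\epsilon$ all tangent planes of an $\epsilon$-geodesic $S$ are close to one and the same $D$, which is the model of $S$. They become uniformly closer to $D$ as $\epsilon\to0$. Theorem B thus gives gap rigidity for every pair without exceptional vectors.

It remains to check the three listed cases.

1. Here $D$ has no ball factor, so there is nothing to check.

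2. Let $Z$ be the central element of $\mathfrak k$ that acts on $\mathfrak p^+$ by $i$, and let $Z_a$ be the corresponding elements for the factors $D_a$ of $D$. The $(H_2)$ condition is $Z=\sum_aZ_a$. Each $Z_a$ is a multiple of $\sum_j[u_j,\bar u_j]$, where $(u_j)$ is a unitary basis of $T^{1,0}_oD_a$.

   Suppose that $x$ is exceptional for the factor $B\cong\mathbb B^k$. The operator $\sum_jR(u_j,\bar u_j)$ of this factor acts on $T_o^{1,0}B$ by $\kappa_B(k+1)/2$, and on $x$ by $\lambda\kappa_Bk$. The other $Z_a$ kill $x$. Hence $[Z,x]=\frac{2\lambda k}{k+1}\,ix\ne ix$, a contradiction.

3. Up to a constant factor, $R(u,\bar u)x=uu^*x+xu^*u$. Let $u$ be a unit vector in the first row, and let $x$ have zero first row. The exceptional condition reads $xu^*u=2\lambda x$. Summing over a unitary basis of the first row gives $x=2\lambda kx$. For $k\ge2$ and $\lambda\in\{0,\frac12\}$, this forces $x=0$. ∎

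## 6. Proof of Theorem D

### Part (a)

Every real or complex hyperbolic space has a closed quotient manifold with positive first Betti number, by Millson [Mi] and Kazhdan [K]. Every symmetric space of noncompact type has a closed quotient manifold, by Borel [Bo]. Taking a product, we get a closed manifold $M=\Gamma\backslash Y$ with a closed one-form $\eta$ that is not exact.

Consider the equation
$$\operatorname{div}\frac{t\eta+du}{\sqrt{1+|t\eta+du|^2}}=0$$
for a function $u$ of mean zero on $M$. Its linearization in $u$ at $(t,u)=(0,0)$ is the Laplacian, which is invertible on Hölder spaces of functions of mean zero. The implicit function theorem and elliptic regularity give smooth solutions $u_t$ for small $t$, and $\eta_t=t\eta+du_t$ tends to $0$ in $C^1$.

The graph of a primitive of $\eta_t$ is a minimal submanifold of $Y\times\mathbb R$, and hence of $Y\times\mathbb RH^2$, where $\mathbb R$ is a geodesic. Let $\Gamma$ act on $\mathbb RH^2$ by translations along this geodesic, through the periods of $\eta_t$. The diagonal action on $Y\times\mathbb RH^2$ is free and properly discontinuous, and it preserves the graph.

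We obtain closed minimal submanifolds whose tangent planes tend uniformly to those of $Y$, with $\sup|\sigma|\to0$. If one of them were totally geodesic, $\eta_t$ would be parallel. It would then vanish, since $Y$ has no Euclidean factor. This is impossible for $t\ne0$, because $[\eta_t]=t[\eta]$.

### Part (b)

We combine a Deligne–Mostow ball quotient with the elliptic curve construction of [EM04, §1]. Maps from such ball quotients to curves go back to Livné and are studied in [De]. Let $\Lambda$ be the $(4,4,4)$ triangle group, so that $\Lambda\backslash\Delta$ is $\mathbb P^1$ with cone points of order $4$ at $0,1,\infty$.

**Step 1.** *For $k\le3$ there are a cocompact lattice $\Gamma\subset\operatorname{Aut}(\mathbb B^k)$ and a nonconstant holomorphic map $\Psi:\mathbb B^k\to\Delta$, equivariant for a homomorphism $\Gamma\to\Lambda$.*

For $k=1$, take the identity. For $k=2,3$ we use the following theorem of Deligne and Mostow [DM].

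> Let $\mu_1,\dots,\mu_{k+3}\in(0,1)$ have sum $2$, with no subset having sum $1$. Suppose that $m_{ij}=(1-\mu_i-\mu_j)^{-1}$ is an integer whenever $i\neq j$ and $\mu_i+\mu_j<1$. Let $\mathcal M$ be the quotient by $\operatorname{PGL}_2(\mathbb C)$ of the set of tuples $(x_i)\in(\mathbb P^1)^{k+3}$ that put total weight less than $1$ at every point. Then $\mathcal M\cong\Gamma\backslash\mathbb B^k$ for a cocompact lattice $\Gamma$, and $\mathbb B^k\to\mathcal M$ has ramification index $m_{ij}$ along the divisor $\{x_i=x_j\}$.

Take $\mu=\frac18(3,3,3,3,4)$ for $k=2$, and $\mu=\frac18(3,3,3,3,3,1)$ for $k=3$. The hypotheses hold, and $m_{ij}=4$ for $i<j\le4$.

No three of $x_1,\dots,x_4$ can coincide. Their cross-ratio is therefore a nonconstant holomorphic map $\mathcal M\to\mathbb P^1$. It takes the values $0,1,\infty$ exactly on the divisors $\{x_i=x_j\}$ with $i<j\le4$. Hence the fibres of the composite $\mathbb B^k\to\mathbb P^1$ over $0,1,\infty$ have all multiplicities divisible by $4$.

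The composite thus lifts locally to $\Delta$, uniquely up to $\Lambda$. Since $\mathbb B^k$ is simply connected, it has a global lift $\Psi$, which is equivariant. The norm $|d\Psi|$ is bounded, by cocompactness.

**Step 2.** *For odd $N$ there are subgroups $\Lambda_N\subset\Lambda$ of finite index and nonconstant holomorphic maps $g_N:\Delta\to\Delta$, equivariant for homomorphisms $\Lambda_N\to\Lambda$, with $|dg_N|\le CN^{-1/2}$ in the Poincaré metric.*

Let $E=\mathbb C/\mathbb Z[i]$ and $\Sigma=\{\frac12,\frac i2\}\subset E$. Let $E_N$ be the orbifold obtained from $E$ by placing cone points of order $2$ at the points $z$ with $Nz\in\Sigma$.

Dividing by the rotation $z\mapsto iz$ exhibits $E_1$ as a fourfold orbifold cover of $\Lambda\backslash\Delta$. Multiplication by $N$ is an orbifold cover $E_N\to E_1$. So $E_N=\Lambda_N\backslash\Delta$ with $\Lambda_N$ of finite index in $\Lambda$.

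For odd $N$ we have $N\Sigma=\Sigma$. The identity of $E$ is then an orbifold map $E_N\to E_1$, and we let $g_N$ be a lift of it to $\Delta$.

The hyperbolic metric of $E_1$ is $w(z)|dz|$, where $w$ is comparable to $\operatorname{dist}(z,\Sigma)^{-1/2}$. That of $E_N$ is $Nw(Nz)|dz|$. Since $\operatorname{dist}(Nz,\Sigma)\le N\operatorname{dist}(z,\Sigma)$,
$$|dg_N|=\frac{w(z)}{Nw(Nz)}\le CN^{-1/2}.$$

**Step 3: the submanifolds.** The map $h_N=g_N\circ\Psi:\mathbb B^k\to\Delta$ is nonconstant and equivariant for a subgroup of finite index in $\Gamma$, and $\sup|dh_N|\to0$. Its graph is therefore invariant under a discrete group of automorphisms of $\mathbb B^k\times\Delta$ that acts cocompactly on it.

Move any point of the graph to the origin by an automorphism of each factor. The Cauchy estimates then show that $\sup|\sigma|\to0$ as $N\to\infty$. The tangent planes tend uniformly to those of $\mathbb B^k\times\{0\}$.

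Suppose that the graph were totally geodesic. Then $h_N$ would be a totally geodesic map, so the pull-back of the Poincaré metric would be parallel. It would thus be a positive multiple of the metric of $\mathbb B^k$. This forces $k=1$ and $|dh_N|=1$, which is false for large $N$.

Finally, write $D=\mathbb B^k\times D'$. Take the product of the graph with $D'$, and of the group with a cocompact lattice of $D'$. The connected subgroup of $\operatorname{Aut}(\Omega)$ associated with $D\times\Delta$ is a finite cover of $\operatorname{Aut}^0(D\times\Delta)$. The preimage of our group in it is discrete, finitely generated and linear. By Selberg's lemma it has a torsion-free subgroup of finite index.

The quotients by these subgroups contain compact complex submanifolds modelled on $D$, with $\sup|\sigma|\to0$, that are not totally geodesic. ∎
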